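\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Dimension-Free Degree Bounds for Ample Cotangent Bundles]{Triangular Fermat-Type Equations and Dimension-Free Degree Bounds for Ample Cotangent Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how small the degrees can be in Debarre's ampleness conjecture. Let $X$ be a general complete intersection of dimension $n\ge2$ and codimension $c$ in complex projective space, or in any smooth projective variety. We prove that $\Omega_X$ is ample in each of the following cases:
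\begin{itemize}
\item $c\ge(1+1/K)n$ for an integer $K\ge 1$, and all degrees are at least $(40K)^{15}$;
\item $c\ge 640000\,n$, and all degrees are at least $2$;
\item $c\ge n$, and all degrees are at least $44n^2$.
\end{itemize}
The first bound does not depend on the dimension. The second answers a question of Coskun and Riedl on intersections of quadrics. Conversely, in $\PP^{n+c}$ equal degrees $d$ must satisfy $d>n^2/(c-n+1)^2$. Hence the optimal degree stays bounded exactly when $(c-n+1)/n$ stays away from zero. It has order $n^2$ when $c=n$, and the codimension needed for quadrics has order $n$.

The proofs specialize to deformed Fermat equations. In characteristic $2$ their differentials form triangular systems, which we link along an expander graph.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

\subsection{Motivation}
A projective manifold with ample cotangent bundle is Kobayashi hyperbolic, and all its subvarieties are of general type. Schneider~\cite{Sch} showed that such a manifold of dimension $n$ can only be embedded in $\PP^{n+c}$ when $c\ge n$. Debarre~\cite{Deb} predicted that this is the only obstruction for complete intersections of large degree.

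\medskip\noindent
{\bf Debarre Ampleness Conjecture.} {\it If $c\ge n$, a general complete intersection in $\PP^{n+c}$ of sufficiently large degrees $d_1,\dots,d_c$ has ample cotangent bundle.}
\medskip

Brotbek proved this for surfaces~\cite{Bro14}, and for $c\ge3n-2$ with equal degrees $d\ge2(n+c)+3$~\cite{Bro16}. The full conjecture was proved by Xie~\cite{Xie} and by Brotbek--Darondeau~\cite{BD}. With $m=n+c$, Xie obtained the bound $d_i\ge m^{m^2}$ and pointed out the problem of finding the optimal one. Deng~\cite{Den} lowered the bound to $(2m)^{m+3}$. See \cite[\S2.3]{Div} for a recent account.

In higher codimension the closest result to ours is due to Coskun and Riedl~\cite{CR}. They proved ampleness when
\[
c\ge2n-2\qquad\text{and}\qquad d_i\ge\frac{(2n-2)(24n-28)}{c-2n+3}+2 .
\]
In particular, degrees $d_i\ge3$ suffice once $n+c\ge48n^2-101n+53$. They end by asking whether degrees $d_i\ge2$ suffice for $c\gg n$.

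If the ratio $c/n$ is fixed, all these bounds grow with $n$. We show that they need not grow, as soon as the ratio exceeds $1$.

\subsection{A Criterion on Curves}
Throughout, $n\ge2$. Let $\Fl$ be the variety of flags $(x,\ell)$, where $\ell\subset\PP^N$ is a line and $x\in\ell$. Let $H$ and $A$ be the pullbacks to $\Fl$ of the hyperplane class and of the Pl\"ucker class. For a smooth $X\subset\PP^N$, the variety $\PP(T_X)$ of tangent lines lies in $\Fl$, and $\Omega_X$ is ample if and only if $A-2H$ is ample on it.

A \emph{curve} in a scheme is a morphism to it from a smooth connected projective curve $C$. For a curve in $\Fl$ we put
\[
h=\deg H|_C,\qquad a=\deg A|_C .
\]
Given forms $F=(F_1,\dots,F_c)$, let $\Sigma(F)\subset\Fl$ be the scheme of flags such that every $F_i|_\ell$ vanishes to order at least $2$ at $x$. We call $F$ \emph{admissible} for a closed subscheme $T\subset\Fl$ if there is a constant $\theta<1/2$ such that
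\[
h\le\theta a\qquad\text{for every curve in }T\cap\Sigma(F).
\]
One admissible $F$ proves ampleness for the general complete intersection. This remains true if $F$ is singular or is defined in characteristic $2$ (Proposition~\ref{pro:special}).

\subsection{Earlier Strategies}
The proofs in \cite{Bro16,Xie,BD} use Fermat-type equations with variable coefficients. They construct symmetric differentials by elimination on each coordinate stratum, and conclude by openness of ampleness. We keep the shape of these equations and the last step, but we avoid the elimination, which makes the bounds exponential. Coskun and Riedl follow \cite{Bro14} instead. They combine Morse inequalities and slanted vector fields with the Grassmannian technique of Riedl--Yang~\cite{RY}, which doubles the required codimension.

A related strategy appears in the work of Hou, Huynh, Merker and Xie~\cite{HHMX} on $2$-jet differentials in dimension two. They obtain generic vanishing theorems from a single perturbed Fermat equation, chosen so that a partial derivative becomes a monomial. Pole orders are then bounded recursively from a triangular system. The remaining conditions are checked modulo a prime, and semicontinuity does the rest. Ampleness is also an open condition which forbids certain objects, namely curves with $a\le2h$, and, like them, we check it on special Fermat-type equations. Triangular systems and a prime also appear in our proof. In our setting the prime simplifies the derivatives themselves, and no computer is needed.

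\subsection{Our Main Results}
The core of the paper consists of two lemmas. Let $\FF$ be an algebraic closure of $\FF_2$.

\begin{lem}[Key Lemma -- Characteristic Two]\label{key2}
Let $M_0\subset\PP^N_\FF$ be a closed subscheme of dimension $m=n+c$, and let $T_0\subset\Fl_\FF$ be a closed subscheme of dimension $2m-1$ lying over $M_0$. Assume one of the following:
\begin{itemize}
\item[(a)] $c=n$ and all $d_i\ge44n^2$;
\item[(b)] $c=\lceil(1+1/K)n\rceil$ for an integer $K\ge1$, with $n\ge2^{18}K^4$ and all $d_i\ge(40K)^{15}$.
\end{itemize}
Then some tuple of forms of degrees $d_1,\dots,d_c$ is admissible for $T_0$.
\end{lem}

\begin{lem}[Key Lemma -- Characteristic Zero]\label{key0}
Let $M\subset\PP^N_\CC$ be smooth of dimension $n+c$, where $c=640000\,n$, and let all $d_i\ge2$. Then some tuple of forms of degrees $d_1,\dots,d_c$ is admissible for $\PP(T_M)$.
\end{lem}

In the next three theorems, $M$ is a smooth complex projective variety of dimension $n+c$, $L$ is a very ample line bundle on $M$, and $X$ is the intersection of general members of $|L^{d_1}|,\dots,|L^{d_c}|$.

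\begin{thm}\label{thm:bounded}
Let $K\ge1$ be an integer. If $c\ge(1+1/K)n$ and all $d_i\ge(40K)^{15}$, then $\Omega_X$ is ample.
\end{thm}

\begin{thm}\label{thm:quadrics}
If $c\ge640000\,n$ and all $d_i\ge2$, then $\Omega_X$ is ample.
\end{thm}

\begin{thm}\label{thm:extremal}
If $c\ge n$ and all $d_i\ge44n^2$, then $\Omega_X$ is ample.
\end{thm}

Theorem~\ref{thm:quadrics} answers the question of Coskun and Riedl. It also replaces their quadratic codimension for cubics by a linear one. The numerical constants are not optimized. The dependence on $n$, however, cannot be improved.

\begin{thm}\label{thm:lower}
Let $X\subset\PP^{n+c}$ be a smooth complete intersection of $c\ge n$ hypersurfaces of degree $d$, and put $s=c-n$. If $\Omega_X$ is nef, then
\[
d-1\ \ge\ \frac{2n^2}{(s+1)(s+2)}+\frac{3n-1}{s+2}.
\]
\end{thm}

For $c\ge n$, let $d(n,c)$ be the least integer such that general complete intersections in $\PP^{n+c}$ with all degrees at least $d(n,c)$ have ample cotangent bundle.

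\begin{cor}\label{cor}
\begin{enumerate}
\item The function $d(n,c)$ is bounded on a set of pairs $(n,c)$ if and only if $(c-n+1)/n$ has a positive lower bound on that set.
\item We have $n^2<d(n,n)\le44n^2$.
\item We have $d(n,c)=2$ for $c\ge640000\,n$, and $d(n,c)>2$ for $c<4n-2$.
\end{enumerate}
\end{cor}

\subsection{Overview of the Paper's Approach}
The proof of Lemma~\ref{key2} has three steps.
\begin{itemize}
\item {\bf Reduction modulo $2$.} In characteristic $2$, squares have zero derivative and the derivative of a quadratic form is a linear combination of Pl\"ucker coordinates. Differentiating $y^d+\sum Q_bG_b^2$, with $d$ even, therefore gives a relation $\sum w_bG_b^2=0$ whose coefficients have degree only $a$ on $C$.
\item {\bf Triangular systems.} The $i$-th relation ties a variable $\xi_i$ to each earlier variable $\xi_j$, with an exponent proportional to $1/(i-j)$. The Newton polygon estimates then telescope instead of multiplying, whichever variables vanish on $C$. One such system proves case~(a).
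\item {\bf Expansion.} For case~(b) we use many small triangular systems and link them by one equation for each edge of an expander graph. Expansion converts the degree bounds along the edges into a bound for $h$, with a loss independent of $n$.
\end{itemize}
Lemma~\ref{key0} uses the same expansion inequality, with a branched cover of a pencil on each edge. A dimension count removes the bad tangent directions, as in Bogomolov's construction by linear sections described in~\cite{Deb}.

\subsection{Structure of the Paper}
Section~\ref{sec:prelim} contains the specialization argument and the expansion inequality. The two Key Lemmas are proved in Sections~\ref{sec:two} and~\ref{sec:zero}, and the theorems in Section~\ref{sec:main}. Section~\ref{sec:further} states what remains open.

\section{\bf Preliminaries}\label{sec:prelim}

\subsection{Flags and Tangent Lines}
A \emph{frame} of a flag is a basis $(x,v)$ of the plane $\hat\ell$ underlying $\ell$, whose first vector represents the marked point. For a form $F$, let $\partial_vF$ be its derivative at $x$ along $v$. Over any ring, $\Sigma(F)$ is defined by
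\[
F_i(x)=\partial_vF_i=0\qquad(1\le i\le c).
\]
By Euler's identity, the derivative of $F_i$ along every vector of $\hat\ell$ then vanishes.

Linear forms $\varphi,\psi$ are sections of $H$, and
\[
\varphi\wedge\psi:=\varphi(x)\psi(v)-\psi(x)\varphi(v)
\]
is a section of $A$. Such sections generate $A$, and $A+H$ is ample. The tautological line of $\PP(T_X)$ is $\operatorname{Hom}(\langle x\rangle,\hat\ell/\langle x\rangle)$, whose dual has class $A-2H$.

Near a point $P$ of a curve in $\Fl$ we choose a regular frame. It trivializes $H$ and $A$, and $\ord_P$ denotes the order of vanishing. A section of $H$ or $A$ that is not identically zero on $C$ has $h$ or $a$ zeros, respectively.

\subsection{Specialization}
We use two standard facts on projective schemes. The sum of a nef class and an ample class is ample~\cite{Kle}. For a proper morphism to a noetherian scheme, ampleness of a line bundle on the fibres is an open condition on the base, without any flatness assumption \cite[Th.~4.7.1]{EGA}.

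\begin{pro}\label{pro:special}
Let $M\subset\PP^N_\CC$ be smooth of dimension $m=n+c$. There are closed subschemes $M_0\subset\PP^N_\FF$ and $T_0\subset\Fl_\FF$, of dimensions $m$ and $2m-1$, with $T_0$ lying over $M_0$, and with the following property. If some tuple of degrees $d_1,\dots,d_c$ is admissible for $T_0$, or for $\PP(T_M)$, then the general complete intersection of these degrees in $M$ has ample cotangent bundle.
\end{pro}

\begin{proof}
The variety $M$ is defined over a finitely generated field $K_0\subset\CC$. Since $\mathbb Q_2$ has infinite transcendence degree over $\mathbb Q$, the field $K_0$ embeds in a finite extension of $\mathbb Q_2$. Hence it embeds in the fraction field of a discrete valuation ring $R$ with residue field $\FF$. Take the closures of $M$ in $\PP^N_R$ and of $\PP(T_M)$ in $\Fl_R$. They are flat over $R$, so their special fibres $M_0$ and $T_0$ have the stated dimensions.

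Suppose that $F$ is admissible for $T_0$, with $\theta$ rational and positive. Then $A-\theta^{-1}H$ is nef on $T_0\cap\Sigma(F)$. As $\theta^{-1}>2$, the class $A-2H$ is a positive combination of this class and $A+H$, so it is ample there.

Tuples of forms are parametrized by an affine space over $R$, which is irreducible. The locus where $A-2H$ is ample is open and contains $F$, so it meets the generic fibre. Ampleness is invariant under field extension. Therefore $A-2H$ is ample on $\PP(T_M)\cap\Sigma(F')$ for a general tuple $F'$ over $\CC$. If $F$ is admissible for $\PP(T_M)$, the same conclusion follows directly over $\CC$.

By Bertini's theorem, a general $F'$ cuts out a smooth $X\subset M$ transversally. Then $\PP(T_M)\cap\Sigma(F')=\PP(T_X)$, so $\Omega_X$ is ample. By openness, the same holds for general members of the complete linear systems.
\end{proof}

\subsection{Expander Graphs and Divisors on a Curve}
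Our graphs are directed and may have multiple edges. For a set $S$ of vertices, $e(S)$ is the number of edges with both ends in $S$.

\begin{pro}\label{pro:graph}
For $q\ge3$ and $\nu\ge2$ there is a graph $\Gamma$ on $\nu$ vertices, with all in-degrees and out-degrees equal to $q$, such that
\begin{equation}\label{eq:mix}
\Bigl|\,e(S)-\frac{q|S|^2}{\nu}\Bigr|\le\lambda|S|\qquad\text{for all }S,\qquad\lambda:=2\sqrt q .
\end{equation}
If $\nu\ge2q$, it can be chosen without loops.
\end{pro}

\begin{proof}
Marcus, Spielman and Srivastava~\cite{MSS} proved that some sum $B$ of $q$ permutation matrices of size $\nu$ has norm at most $2\sqrt{q-1}$ on the orthogonal complement of the constants. Take $B$ as adjacency matrix. Writing the indicator function of $S$ as a constant plus an orthogonal vector gives \eqref{eq:mix}; this is the mixing lemma of Alon--Chung~\cite{AC}. If $\nu\ge2q$, each row and column of $B$ has at least $\nu/2$ zero entries. By Hall's theorem, a permutation of the columns then makes the diagonal zero, and it does not change the norm.
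\end{proof}

For a divisor $Z$ on a curve, $Z^+$ denotes its positive part.

\begin{lem}\label{lem:exp}
Let $W$ be a set of vertices of $\Gamma$, and let $h,\eta,\delta\ge0$. For $g\in W$, let $Z_g$ be an effective divisor on a curve $C$, with $h-\eta\le\deg Z_g\le h$. Assume that each point of $C$ lies outside $Z_g$ for at least $\delta\nu$ vertices $g\in W$. Then
\[
\sum_{g\to g'}\deg(Z_g-Z_{g'})^+\ \ge\ |W|\bigl((q\delta-2\lambda)h-q\eta\bigr),
\]
where the sum runs over the edges with both ends in $W$.
\end{lem}

\begin{proof}
We have $(Z_g-Z_{g'})^+=Z_g-\min(Z_g,Z_{g'})$. By \eqref{eq:mix} and $e(W)\le q|W|$,
\[
\sum_{g\to g'}\deg Z_g\ \ge\ e(W)(h-\eta)\ \ge\ |W|\Bigl(\frac{q|W|}{\nu}-\lambda\Bigr)h-q|W|\eta .
\]
For $P\in C$ and an integer $t\ge1$, let $S_{P,t}$ be the set of $g\in W$ such that $Z_g$ has multiplicity at least $t$ at $P$. Then $|S_{P,t}|\le|W|-\delta\nu$ and $\sum_{P,t}|S_{P,t}|\le|W|h$. Hence
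\[
\sum_{g\to g'}\deg\min(Z_g,Z_{g'})=\sum_{P,t}e(S_{P,t})\ \le\ \Bigl(\frac{q|W|}{\nu}-q\delta+\lambda\Bigr)|W|h .
\]
Subtract the second estimate from the first.
\end{proof}

\section{\bf Proof of Key Lemma~\ref{key2}}\label{sec:two}

In this section we work over $\FF$. Fix linear forms $x_0,\dots,x_n,y_1,\dots,y_c$ with no common zero on $M_0$. Each equation below will have the shape
\[
F_i=y_i^{d_i}+\bigl(\text{an element of the ideal }(x_0,\dots,x_n)\bigr).
\]
Consequently:
\begin{equation}\label{eq:bpf}
x_0,\dots,x_n\ \text{ have no common zero on }T_0\cap\Sigma(F).
\end{equation}
In characteristic $2$ we have $\partial_v(G^2)=0$ and $\partial_v(\varphi\psi)=\varphi\wedge\psi$. So the derivatives of quadratic forms are exactly the linear combinations of the sections $\varphi\wedge\psi$.

\subsection{Triangular Systems}
For integers $1\le i\le k$ and $2k^2\le E\le D$, put
\[
G_i^{D,E}(\xi_0,\dots,\xi_k)=\sum_{j=0}^{i-1}\xi_i^{\,D-\lfloor E/(i-j)\rfloor}\,\xi_j^{\,\lfloor E/(i-j)\rfloor}.
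\]
This is a form of degree $D$, and the exponent of $\xi_j$ is always positive.

\begin{lem}\label{lem:tri}
Let $\xi_0,\dots,\xi_k$ be elements, not all zero, of a field of characteristic $2$ with a discrete valuation $\ord$. Let $j_0$ be the least index with $\xi_{j_0}\ne0$, and let $\mu\ge0$. Suppose that for each $i>j_0$ with $\xi_i\ne0$ there is a relation
\[
\sum_{b=0}^{B}w_b\,G_i^{D,E_b}(\xi)^2=0,\qquad w_0\ne0 .
\]
Here $B,D,E_b,w_b$ may depend on $i$. Suppose also that, for $1\le b\le B$,
\[
E_b-E_0\ge2k,\qquad\ord w_0-\ord w_b\le\mu\,(E_b-E_0).
\]
Then $\ord\xi_{j_0}-\min_i\ord\xi_i\le k\mu$.
\end{lem}

\begin{proof}
For $\xi_i\ne0$ put $u_i=\ord\xi_{j_0}-\ord\xi_i$. Let $U(r)=r(r+k)$ and $\mu'=\mu/(2k)$. We prove by induction on $i$ that
\[
u_i\le U(i-j_0)\,\mu'.
\]
This is clear for $i=j_0$, and it implies the lemma because $U(k)\mu'=k\mu$.

Let $i>j_0$ and $r=i-j_0$. Expand the squares and divide the relation by $\xi_i^{2D}$. The term with indices $(j,b)$ is $w_b(\xi_j/\xi_i)^{2e}$, where $e=\lfloor E_b/(i-j)\rfloor$. The term $(j_0,0)$ is nonzero and has order $\ord w_0+2e_0u_i$, where $e_0=\lfloor E_0/r\rfloor$. Since the sum vanishes, some other nonzero term $(j,b)$ has no larger order. Put $s=j-j_0$, so that $0\le s<r$ and $(s,b)\ne(0,0)$. The order of this term is $\ord w_b+2e(u_i-u_j)$. Using the induction hypothesis, we get
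\begin{equation}\label{eq:val}
(e-e_0)u_i\ \le\ eu_j+\tfrac12(\ord w_0-\ord w_b)\ \le\ \bigl(eU(s)+k(E_b-E_0)\bigr)\mu'.
\end{equation}

We claim that
\begin{equation}\label{eq:num}
(e-e_0)U(r)\ >\ eU(s)+k(E_b-E_0).
\end{equation}
We have $U(r)-U(s)=(r-s)(r+s+k)$, together with $e(r-s)\ge E_b-(r-s-1)$ and $e_0r\le E_0$. So the difference of the two sides of \eqref{eq:num} is at least
\[
(E_b-E_0)(r+s)+E_0s-(r-s-1)(r+s+k).
\]
If $s\ge1$, this is positive because $(r-s-1)(r+s+k)\le(k-s)(2k+s)<2k^2\le E_0s$. If $s=0$, then $b\ge1$, and it is positive because $(E_b-E_0)r\ge2kr>(r-1)(r+k)$. This proves \eqref{eq:num}.

In particular $e>e_0$. Now \eqref{eq:val} and \eqref{eq:num} give $u_i\le U(r)\mu'$.
\end{proof}

When we apply the lemma, we discard the initial coefficients that vanish and renumber the others.

\subsection{Choice of the Equations in Case (a)}\label{sub:a}
Here $c=n$ and $\dim T_0=4n-1$. Choose quadratic forms $Q_0,\dots,Q_{4n-1}$ such that the sections $w_b=\partial_vQ_b$ of $A$ have no common zero on $T_0$. Put
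\[
E_b=2n^2+b(4n+1)\quad(0\le b<4n),\qquad E_{4n}=E_{4n-1}+4n^2=22n^2-1 .
\]
Let $D_i=\lfloor d_i/2\rfloor-1\ge E_{4n}$, and let $G_{i,b}=G_i^{D_i,E_b}(x_0,\dots,x_n)$. Define
\[
\Phi_i=y_i^{2D_i+2}+\sum_{b=0}^{4n-1}Q_b\,G_{i,b}^2,\qquad
F_i=\begin{cases}\Phi_i&\text{if $d_i$ is even},\\ y_i\Phi_i+x_i^3\,G_{i,4n}^2&\text{if $d_i$ is odd}.\end{cases}
\]

Let $C$ be a curve in $T_0\cap\Sigma(F)$. Let $j_0$ and $b_0$ be the least indices such that $x_{j_0}$ and $w_{b_0}$ are not identically zero on $C$. For each $i>j_0$ with $x_i\not\equiv0$ we obtain a relation on $C$, as follows.
\begin{itemize}
\item If $d_i$ is even, then $\partial_vF_i=0$ reads $\sum_{b<4n}w_bG_{i,b}^2=0$.
\item If $d_i$ is odd and $y_i\not\equiv0$, then $\partial_v(F_i/y_i)=0$ reads
\[
\sum_{b<4n}w_bG_{i,b}^2+\frac{x_i^2\,(x_i\wedge y_i)}{y_i^2}\,G_{i,4n}^2=0 .
\]
The last coefficient has order at least $-2\ord_Py_i$ at each point $P$.
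\item If $d_i$ is odd and $y_i\equiv0$, then $F_i=0$ gives $G_{i,4n}^2=0$.
\end{itemize}
Since $4n^2\ge4n+1$, Lemma~\ref{lem:tri} applies at each $P\in C$, with $k=n$ and
\[
\mu=\frac{\ord_Pw_{b_0}}{4n+1}+\frac{1}{2n^2}\sum_{y_i\not\equiv0}\ord_Py_i .
\]
By \eqref{eq:bpf}, $\min_i\ord_Px_i=0$, so $\ord_Px_{j_0}\le n\mu$. Summing over $P$ gives
\[
h\le\frac{n}{4n+1}\,a+\frac h2,\qquad\text{that is,}\qquad h\le\frac{2n}{4n+1}\,a .
\]
This proves case~(a).

\subsection{Coefficients in General Position}
In case~(b) each equation may have only boundedly many terms, so its derivative can vanish identically on $C$. We show that this happens for few equations. Fix $\beta\ge1$, and consider equations
\begin{equation}\label{eq:Fe}
F_e=y_e^{d_e}+\sum_{b=0}^{\beta-1}Q_{e,b}\,G_{e,b}^2\qquad(1\le e\le c).
\end{equation}
Here the $G_{e,b}$ are fixed forms in $x_0,\dots,x_n$ of degree $D_e=\lfloor(d_e-1)/2\rfloor$, and the $Q_{e,b}$ are forms on $\PP^N$ of degree $d_e-2D_e\in\{1,2\}$.

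\begin{lem}\label{lem:dead}
For general $Q_{e,b}$, every curve $C$ in $T_0\cap\Sigma(F)$ carries sections $w_{e,b}$ of $A|_C$ with the following properties. For each $e$ we have $\sum_bw_{e,b}G_{e,b}^2=0$. Fewer than $2m/\beta$ indices $e$ are \emph{dead}, meaning that $w_{e,b}\equiv0$ for all $b$.
\end{lem}

\begin{proof}
We first define $w_{e,b}$ at a flag. If $d_e$ is even, put $w_{e,b}=\partial_vQ_{e,b}$. Then $\sum_bw_{e,b}G_{e,b}^2=\partial_vF_e$.

If $d_e$ is odd, consider the list consisting of $y_e$ followed by the homogeneous coordinates. Let $z$ be its first member that does not vanish on all of $\ell$. The vector $v'=z(x)v-z(v)x$ of $\hat\ell$ is nonzero, and $y_e(v')=0$. Put $w_{e,b}=Q_{e,b}(v')=z\wedge Q_{e,b}$. Then $\sum_bw_{e,b}G_{e,b}^2=\partial_{v'}F_e$.

In both cases the relation holds on $\Sigma(F)$. Moreover, at a given flag, $w_{e,b}=0$ is one nontrivial linear condition on $Q_{e,b}$. Thus, for a given set of $\rho$ indices, the pairs (flag of $T_0$, choice of the $Q_{e,b}$) at which these indices are all dead form a constructible set of codimension at least $\rho\beta$. Since $\dim T_0=2m-1$, a general choice has $\rho\beta<2m$ at every flag of $T_0$.

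On a dense open subset of $C$ the form $z$ is constant for each $e$. We use this $z$ to define $w_{e,b}$ on all of $C$, and we count dead indices at a general point.
\end{proof}

\subsection{End of the Proof of Key Lemma~\ref{key2}}
Assume (b), so that $m\le3n$. Put
\[
\delta=\frac1{8K},\qquad q=2^{12}K^2,\qquad k=4Kq,\qquad\beta=48Kk,\qquad\Delta=600K\beta k^2 .
\]
Then $\lambda=2\sqrt q=q\delta/4$, and
\[
2k^2+\beta\Delta<10^{23}K^{15}\le D_e\qquad\text{for every }e.
\]
Let $\nu=\lfloor c/(k+q)\rfloor$. Since $n\ge10Kk$, we have
\begin{equation}\label{eq:nu}
\nu\ \ge\ \frac nk\Bigl(1+\frac3{4K+1}\Bigr)-1\ \ge\ \frac nk\Bigl(1+\frac1{2K}\Bigr),
\qquad\text{hence}\qquad\nu-\frac nk\ge\frac{\nu}{3K}.
\end{equation}

\smallskip\noindent{\bf The equations.}
Let $\Gamma$ be the graph of Proposition~\ref{pro:graph}. To each vertex $g$ attach $k+1$ linear forms $\tau_{g,0},\dots,\tau_{g,k}$ in $x_0,\dots,x_n$. Choose them so that any $n+1$ of all these forms are linearly independent. We use the equations \eqref{eq:Fe} with general $Q_{e,b}$, and with $G_{e,b}$ as follows.
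\begin{itemize}
\item For each vertex $g$ and each $1\le i\le k$, one index $e$ receives
\[
G_{e,b}=G_i^{D_e,\,2k^2+b\Delta}(\tau_{g,0},\dots,\tau_{g,k}).
\]
\item For each edge $g\to g'$, one index $e$ receives
\[
G_{e,b}=\sum_{i,j=0}^{k}\tau_{g,i}^{\,r_e(1+i+j+b)}\,\tau_{g',j}^{\,D_e-r_e(1+i+j+b)},\qquad r_e=\Bigl\lfloor\frac{D_e}{2\beta}\Bigr\rfloor .
\]
All exponents are positive, since $2k+\beta<2\beta$. Also $2r_e\ge\Delta$ and $D_e\le4\beta r_e$.
\end{itemize}
This uses $\nu(k+q)\le c$ indices. For the remaining ones we put $G_{e,b}=0$.

Let $C$ be a curve in $T_0\cap\Sigma(F)$. By Lemma~\ref{lem:dead}, the number of dead indices is at most
\[
\frac{6n}{\beta}=\frac{n}{8Kk}\le\delta\nu .
\]
Let $W$ be the set of vertices $g$ such that some $\tau_{g,i}$ is not identically zero on $C$, and none of the $k$ indices attached to $g$ is dead. For $g\in W$, let $i(g)$ be the least $i$ with $\tau_{g,i}\not\equiv0$, and put
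\[
f_P(g)=\min_i\ord_P\tau_{g,i},\qquad\alpha_P(g)=\ord_P\tau_{g,i(g)}-f_P(g),\qquad Z_g=\sum_Pf_P(g)\,P .
\]

By \eqref{eq:bpf}, at most $n$ of the forms vanish at a given point $P$. So at most $n/k$ vertices have all their forms vanishing at $P$. By \eqref{eq:nu}, the point $P$ lies outside $Z_g$ for at least $\nu/(3K)-\delta\nu\ge\delta\nu$ vertices of $W$. In particular $|W|\ge\delta\nu$.

\smallskip\noindent{\bf Vertices.}
Let $g\in W$. For each of its $k$ indices, take the first coefficient $w_{e,b}$ that is not identically zero. Apply Lemma~\ref{lem:tri} at $P$, with $\mu$ equal to the sum of the orders of these $k$ sections divided by $\Delta$. Summing over $P$, we obtain
\begin{equation}\label{eq:vertex}
0\le h-\deg Z_g=\sum_P\alpha_P(g)\le\eta,\qquad\eta:=\frac{k^2a}{\Delta}.
\end{equation}

\smallskip\noindent{\bf Edges.}
Let $g\to g'$ be an edge inside $W$ whose index $e$ is not dead. Let $b_0$ be the least $b$ with $w_{e,b}\not\equiv0$. Expand the relation of Lemma~\ref{lem:dead} into terms indexed by $(i,j,b)$. Fix a point $P$ where $f:=f_P(g)$ exceeds $f':=f_P(g')$.

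The term $(i(g),i(g'),b_0)$ is nonzero. With $t=r_e(1+i(g)+i(g')+b_0)$, its order is at most
\[
\ord_Pw_{e,b_0}+2tf+2(D_e-t)f'+2D_e\bigl(\alpha_P(g)+\alpha_P(g')\bigr).
\]
Every other nonzero term has a larger value of $i+j+b$. Its order is therefore at least
\[
2tf+2(D_e-t)f'+2r_e(f-f').
\]
Since the terms add up to zero,
\[
2r_e(f-f')\le\ord_Pw_{e,b_0}+2D_e\bigl(\alpha_P(g)+\alpha_P(g')\bigr).
\]
Summing over such points $P$ and using \eqref{eq:vertex}, we get
\begin{equation}\label{eq:edge}
\deg(Z_g-Z_{g'})^+\le\frac a\Delta+8\beta\eta\le(8\beta+1)\eta .
\end{equation}

\smallskip\noindent{\bf Conclusion.}
There are at most $q|W|$ edges inside $W$. At most $\delta\nu\le|W|$ of them are dead, and each dead edge contributes at most $h$ to the sum in Lemma~\ref{lem:exp}. That lemma and \eqref{eq:edge} give
\[
\frac{q\delta}2\,h-q\eta\ \le\ h+q(8\beta+1)\eta .
\]
As $1\le q\delta/4$, we obtain $\delta h/4\le9\beta\eta$. Hence
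\[
h\le\frac{288K\beta k^2}{\Delta}\,a=0.48\,a .
\]
This proves case~(b). \qed

\section{\bf Proof of Key Lemma~\ref{key0}}\label{sec:zero}

\subsection{Choice of the Equations}
We now work over $\CC$, with $m=\dim M=n+c$. Let $\Gamma$ be a graph without loops as in Proposition~\ref{pro:graph}, with
\[
q=64,\qquad\lambda=16,\qquad\nu=2000\,n .
\]
It has $c/5$ edges, so we may label the degrees $d_{e,j}$ by an edge $e$ and an index $1\le j\le5$. Choose pairwise disjoint sets $\Lambda_{e,j}$ of prime numbers, with $|\Lambda_{e,j}|=d_{e,j}$. Take general linear forms $\tau_g$ and $y_{e,j}$ on $\PP^N$. For an edge $e\colon g\to g'$ put
\[
F_{e,j}=y_{e,j}^{\,d_{e,j}}-\prod_{\alpha\in\Lambda_{e,j}}(\tau_{g'}-\alpha\tau_g).
\]

\subsection{Degenerate Edges}
\begin{lem}\label{lem:count}
At every flag of $\PP(T_M)\cap\Sigma(F)$:
\begin{enumerate}
\item at most $n$ of the forms $\tau_g$ vanish at $x$;
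\item at most $11136\,n$ edges $g\to g'$ satisfy $\tau_g(x)\tau_{g'}(x)\ne0$ and $\tau_g\wedge\tau_{g'}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u,u'\in\CC^{\nu+c}$ be the lists of values of our linear forms at $x$ and at $v$. For a fixed frame, $(u,u')$ is a surjective linear function of the choice of forms. Consider constructible sets of values that are invariant under change of frame. For a general choice of forms, $u$ avoids a given such set of codimension greater than $m$, at all points of $M$. Likewise $(u,u')$ avoids a given such set of codimension greater than $2m-1$, at all flags of $\PP(T_M)$. Only finitely many sets will occur.

Let $S=\{g:\tau_g(x)=0\}$, and let $W$ be its complement. The equations $F_{e,j}(x)=0$ determine the values $y_{e,j}(x)$ from the values $\tau_g(x)$, up to finitely many choices. So the possible $u$ with a given $S$ have codimension at least $|S|+c$. This proves (1). By \eqref{eq:mix}, it follows that $e(S)\le17n$.

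Call an edge $e\colon g\to g'$ inside $W$ \emph{ramified} if $\tau_{g'}(x)=\alpha\tau_g(x)$ for some $\alpha\in\bigcup_j\Lambda_{e,j}$. Distinct primes are multiplicatively independent, so the ramified edges contain no cycle, even with orientations ignored. If there are $R$ of them, they impose $R$ independent conditions on the values $\tau_g(x)$.

Partition $W$ into classes according to the value of $\tau_g(v)/\tau_g(x)$, and let $\kappa$ be the number of classes. Fix $S$, the ramified edges with their primes, and the partition. We count parameters.
\begin{itemize}
\item The list $u$ depends on at most $\nu-|S|-R$ parameters.
\item Given $u$, the values $\tau_g(v)$ depend on at most $|S|+\kappa$ parameters.
\item The equation $\partial_vF_{e,j}=0$ then determines $y_{e,j}(v)$, unless $y_{e,j}(x)=0$. This exception occurs for five values of $j$ on an edge inside $S$, for one value on a ramified edge, and never otherwise.
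\end{itemize}
So $(u,u')$ lies in a set of dimension at most $\nu+\kappa+5e(S)$. Its codimension in $\CC^{2(\nu+c)}$ must be at most $2m-1$. Therefore
\[
|W|-\kappa\le\nu-\kappa\le2n+5e(S)\le87n .
\]
The classes with at least two elements thus cover at most $174n$ vertices. Every edge in (2) starts at one of these vertices, and $64\cdot174=11136$.
\end{proof}

\subsection{End of the Proof of Key Lemma~\ref{key0}}
Let $C$ be a curve in $\PP(T_M)\cap\Sigma(F)$. Let $W$ be the set of vertices with $\tau_g\not\equiv0$ on $C$, and let $Z_g$ be the divisor of $\tau_g$. It has degree $h$. By Lemma~\ref{lem:count}(1), we have $|W|\ge1999n$, and Lemma~\ref{lem:exp} applies with $\eta=0$ and $\delta=1-1/2000$.

Consider an edge $e\colon g\to g'$ inside $W$ with $\tau_g\wedge\tau_{g'}\not\equiv0$. The degree of the rational function $\zeta=\tau_{g'}/\tau_g$ on $C$ is $\deg(Z_g-Z_{g'})^+$. We claim that
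\begin{equation}\label{eq:five}
\deg\zeta\le a/5 .
\end{equation}
We may assume that $\zeta$ is not constant. Put $\omega_j=y_{e,j}/\tau_g$ and $p_j(\zeta)=\prod_{\alpha\in\Lambda_{e,j}}(\zeta-\alpha)$. The equations $F_{e,j}=\partial_vF_{e,j}=0$ give
\[
\omega_j^{\,d_{e,j}}=p_j(\zeta),\qquad
d_{e,j}\,\omega_j^{\,d_{e,j}-1}\,(\tau_g\wedge y_{e,j})=p_j'(\zeta)\,(\tau_g\wedge\tau_{g'}).
\]
At a point $P$ where $\zeta(P)=\alpha\in\Lambda_{e,j}$, the function $p_j'(\zeta)$ is a unit. Hence
\[
\ord_P(\tau_g\wedge\tau_{g'})\ge\Bigl(1-\frac1{d_{e,j}}\Bigr)\ord_P(\zeta-\alpha).
\]
Summing over $P$, $\alpha$ and $j$ gives $a\ge\sum_j(d_{e,j}-1)\deg\zeta\ge5\deg\zeta$, which is \eqref{eq:five}.

By Lemma~\ref{lem:count}(2) at a general point of $C$, there are at most $11136n\le5.58\,|W|$ other edges inside $W$. Each of them contributes at most $h$ to the sum in Lemma~\ref{lem:exp}. Since $q\delta-2\lambda=31.968$, that lemma gives
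\[
31.968\,h\le5.58\,h+\frac{64}{5}\,a .
\]
Thus $h\le0.49\,a$. \qed

\section{\bf Proof of the Main Results}\label{sec:main}

\subsection{Proof of Theorems~\ref{thm:bounded}, \ref{thm:quadrics} and~\ref{thm:extremal}}
Embed $M$ in $\PP^N$ by $L$. We may always decrease $c$. Indeed, for $c'\le c$, general hypersurfaces of degrees $d_{c'+1},\dots,d_c$ cut out a smooth $M'\subset M$ of dimension $n+c'$. If Proposition~\ref{pro:special} applies to $M'$ and $d_1,\dots,d_{c'}$, we obtain one smooth complete intersection in $M$ with ample cotangent bundle. Openness then gives the general one.

For Theorem~\ref{thm:extremal}, reduce to $c=n$ and use Lemma~\ref{key2}(a). For Theorem~\ref{thm:quadrics}, reduce to $c=640000\,n$ and use Lemma~\ref{key0}.

For Theorem~\ref{thm:bounded}, suppose first that $n<2^{18}K^4$. Then $44n^2<(40K)^{15}$, and Theorem~\ref{thm:extremal} applies. Otherwise reduce to $c=\lceil(1+1/K)n\rceil$ and use Lemma~\ref{key2}(b). \qed

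\subsection{Proof of Theorem~\ref{thm:lower}}
This is a Segre class computation of the kind used in~\cite{Bro14,CR}. Since $\Omega_X$ is nef, we have $d\ge2$. Let $Y\subset X\times\PP^{n+c}$ be the variety of pairs $(x,u)$ such that $u$ lies in the embedded tangent space of $X$ at $x$. Let $H$ and $H'$ be the hyperplane classes of the two factors. Then $Y$ has dimension $2n$, and it is the complete intersection of $c$ divisors of class $H'+(d-1)H$.

The variety $Y$ is also the projective bundle of quotients of the first jet bundle $J^1\mathcal O_X(1)$, with tautological class $H'$. The bundle $J^1\mathcal O_X(1)\otimes\mathcal O_X(-1)$ is an extension of $\mathcal O_X$ by $\Omega_X$, hence nef. So $H'-H$ is nef on $Y$. As $H'+H$ is ample, $H'-\varepsilon H$ is ample on $Y$ for $0\le\varepsilon<1$. Therefore
\[
0<(H'-\varepsilon H)^{2n}\cdot Y=(d-1)^n\deg X\cdot f\Bigl(\frac{\varepsilon}{d-1}\Bigr),\qquad
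f(z):=\sum_{j=0}^n\binom{2n}{j}\binom{c}{n-j}(-z)^j .
\]

In terms of Jacobi polynomials, $f(z)=(1+z)^nP_n^{(s,n)}\bigl(\frac{1-z}{1+z}\bigr)$ \cite[(4.3.2)]{Sze}. The zeros of $P_n^{(s,n)}$ lie in $(-1,1)$, so $f$ has $n$ positive zeros. Let $t_1,\dots,t_n$ be their reciprocals. The inequality above shows that every $t_i\le d-1$. The first two elementary symmetric functions of the $t_i$ are
\[
\sigma_1=\frac{2n^2}{s+1},\qquad\sigma_2=\frac{n^2(2n-1)(n-1)}{(s+1)(s+2)} .
\]
Hence
\[
d-1\ \ge\ \frac{\sum t_i^2}{\sum t_i}=\sigma_1-\frac{2\sigma_2}{\sigma_1}=\frac{2n^2}{(s+1)(s+2)}+\frac{3n-1}{s+2}.
\]
\qed

\subsection{Proof of Corollary~\ref{cor}}
Theorem~\ref{thm:lower} gives $d(n,c)>n^2/(c-n+1)^2$. This proves the necessity in (1). Together with Theorem~\ref{thm:extremal}, it also proves (2).

Suppose that $(c-n+1)/n\ge\varepsilon>0$. If $n\le2/\varepsilon$, Theorem~\ref{thm:extremal} bounds $d(n,c)$ in terms of $\varepsilon$. Otherwise $c\ge(1+\varepsilon/2)n$, and Theorem~\ref{thm:bounded} does so. This completes (1).

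For $d=2$, Theorem~\ref{thm:lower} forces $s+2>3n-1$, that is, $c\ge4n-2$. With Theorem~\ref{thm:quadrics} this gives (3). \qed

\section{\bf Further Perspectives}\label{sec:further}

\subsection{The Intermediate Range}
We have not determined the order of $d(n,c)$ when $c-n$ tends to infinity more slowly than $n$. In terms of $n/(c-n+1)$, our lower bound has exponent $2$ and our upper bound has exponent $15$. The expansion step is responsible for much of this gap.

\begin{ques}
Is there an absolute constant $C_0$ such that
\[
d(n,c)\le\max\Bigl\{2,\ \frac{C_0\,n^2}{(c-n+1)^2}\Bigr\}\qquad\text{for all }c\ge n\,?
\]
\end{ques}

\begin{ques}
Let $c(n)$ be the least $c$ such that a general intersection of $c$ quadrics in $\PP^{n+c}$ has ample cotangent bundle. Does $c(n)/n$ converge, and to what limit?
\end{ques}

\subsection{Explicit Examples}
\begin{rem}
For $M=\PP^{2n}$ with coordinates $X_0,\dots,X_{2n}$, the equations of Section~\ref{sub:a} can be written over $\FF_2$. Take the coordinates as the forms $x_i,y_i$, and take $Q_b=\sum_{i<j,\ i+j=b}X_iX_j$. If a line has pivots $i_0<j_0$ in echelon form, then $w_{i_0+j_0}=X_{i_0}\wedge X_{j_0}$ is nonzero on it. So the $w_b$ have no common zero. The open set in the proof of Proposition~\ref{pro:special} contains every lift of $F$. Consequently, every smooth complete intersection defined by integer forms congruent to these $F_i$ modulo $2$ has ample cotangent bundle.
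\end{rem}

\end{document}
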